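\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}

\def\ep{\varepsilon}
\def\en{\mathbb N}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\setsep}{;\,}

\title[Schur property and embeddings into $\ell_1$]{Quantitative Schur property and coarse Lipschitz embeddings into $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kalton proved that a Banach space which coarse Lipschitz embeds into $\ell_p$, $1<p<\infty$, is isomorphic to a subspace of $\ell_p$. We show that this fails for $p=1$. In fact, the Banach spaces which coarse Lipschitz embed into $\ell_1$ with distortion arbitrarily close to $1$ are exactly the subspaces of $L_1$ with the $1$-Schur property. They include spaces without the Radon--Nikod\'ym property, and we obtain a subspace of $\ell_1$ uniformly homeomorphic to a space without this property. We further prove that a subspace of $L_1$ coarse Lipschitz embeds into $\ell_1$ whenever it has uniformly equivalent norms whose Schur constants tend to $1$. The uniformity cannot be dropped: for each $c>1$ we construct a subspace of $L_1$ with the $c$-Schur property which admits no such embedding.
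\end{abstract}

\maketitle

\section{Introduction}

The Schur property of $\ell_1$ holds in an exact quantitative form: the oscillation of any bounded sequence in the norm equals its oscillation in the weak topology. This was proved by Kalenda and Spurn\'y \cite{KS}. They say that a Banach space has the \emph{$c$-Schur property} if the first oscillation never exceeds $c$ times the second one, and the \emph{quantitative Schur property} if this holds for some $c$. The closely related strong Schur property appeared earlier in the study of subspaces of $L_1$ by Bourgain and Rosenthal \cite{BR} and by Godefroy, Kalton and Li \cite{GKL}. These notions were compared by Kalenda \cite{Kal}, the optimal constants in the comparison were found in \cite{NPS}, and Lipschitz-free spaces were treated in \cite{Kal,CK}.

We relate the Schur constant to the nonlinear geometry of $\ell_1$. A Banach space $X$ \emph{coarse Lipschitz embeds} into a Banach space $Y$ \emph{with distortion $D\ge1$} if there are a mapping $f:X\to Y$ and $\theta\ge0$ such that
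\begin{equation}\label{eq:CL}
\norm{x-y}-\theta\le\norm{f(x)-f(y)}\le D\norm{x-y}+\theta,\quad x,y\in X.
\end{equation}
Such an embedding exists, for example, if $X$ is uniformly homeomorphic to a subspace of $Y$.

A basic problem is to describe the spaces which embed in this way into a given classical space. For $\ell_p$ with $1<p<\infty$ it was solved by Kalton \cite{K13} (see also \cite[Theorem 3.24]{GLZ}): these spaces are just the isomorphic copies of subspaces of $\ell_p$. For $p=1$, Ribe's theorem \cite{Ribe} and Kalton's methods give a necessary condition. The space must be isomorphic to a subspace of $L_1$ and have the quantitative Schur property. If $\theta=0$, a differentiation argument yields even a linear embedding into $\ell_1$ \cite[Chapter 7]{BL}. As far as we know, it has not been decided whether a linear embedding exists in general, nor whether the necessary condition is sufficient.

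We answer both questions in the negative, and we solve the almost isometric version of the problem completely. The paper is arranged in the following way.

Section~\ref{sec:prel} contains the facts on sequences in $L_1$ which we need, together with a gluing lemma.

In Section~\ref{sec:nec} we give the necessary condition with an explicit constant. A subspace of $L_1$ which coarse Lipschitz embeds into $\ell_1$ with distortion $D$ has the $(2D-1)$-Schur property.

Section~\ref{sec:main} contains the main result, Theorem~\ref{T:main}. \emph{A Banach space coarse Lipschitz embeds into $\ell_1$ with each distortion $D>1$ if and only if it is isometric to a subspace of $L_1$ and has the $1$-Schur property.} This applies to the space of Bourgain and Rosenthal \cite{BR}, which fails the Radon--Nikod\'ym property, and to its variant with the Daugavet property due to Kadets and Werner \cite{KW}. So Kalton's theorem has no analogue for $p=1$. We also deduce that linear embeddability into $\ell_1$ is not preserved by uniform homeomorphisms.

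In Section~\ref{sec:renorm} we prove an isomorphic sufficient condition. A subspace of $L_1$ coarse Lipschitz embeds into $\ell_1$ if for each $c>1$ it has an equivalent norm with the $c$-Schur property, the constant of equivalence being independent of $c$. These norms need not come from embeddings into $L_1$.

In Section~\ref{sec:example} we show that the value $1$ is a sharp threshold. For each $c>1$ there is a subspace of $L_1$ with the $c$-Schur property which does not coarse Lipschitz embed into $\ell_1$ with any distortion. This space has no equivalent norm with the $1$-Schur property.

The last section lists questions which remain open.

\section{Preliminaries -- sequences and truncations in $L_1$}\label{sec:prel}

All Banach spaces are real, subspaces are closed, $B_X$ is the closed unit ball of $X$, and $L_1=L_1[0,1]$. For a bounded sequence $(x_n)$ in $X$ we set
$$\sigma(x_n)=\sup_{x^*\in B_{X^*}}\limsup_n\abs{x^*(x_n)}.$$
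This is the supremum of the norms of the weak$^*$-cluster points of $(x_n)$ in $X^{**}$. It does not depend on the ambient space, and it does not increase if we pass to a subsequence or apply an operator of norm at most one. By \cite[Proposition 5.1]{Kal}, $X$ has the $c$-Schur property if and only if
\begin{equation}\label{eq:schur}
\limsup_n\norm{x_n}\le c\,\sigma(x_n)\quad\mbox{for each bounded sequence $(x_n)$ in $X$}.
\end{equation}
We will use only this form of the definition. An $\ell_1$-sum of finite-dimensional spaces has the $1$-Schur property by \cite[Theorem 7.4]{Kal}.

Let us call a sequence $(x_n)$ in $L_1$ \emph{split, with parameters $(u,a,b)$}, if
$$x_n=u+v_n+d_n,$$
where $u\in L_1$, $(v_n)$ is weakly null, the functions $d_n$ have pairwise disjoint supports, $\norm{v_n}\to a$ and $\norm{d_n}\to b<\infty$. By the subsequence splitting lemma and the Dunford--Pettis theorem (see \cite[Section 5.2]{AK}), each bounded sequence in $L_1$ has a split subsequence. Hence in a subspace of $L_1$ it is enough to check \eqref{eq:schur} for split sequences. The measures of the supports of $d_n$ tend to zero, so
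\begin{equation}\label{eq:orth}
\norm{w_n+d_n}-\norm{w_n}\to b\quad\mbox{whenever $(w_n)$ is uniformly integrable}.
\end{equation}
Further, we have
\begin{equation}\label{eq:sigma}
\sigma(x_n)=\norm{u}+b\quad\mbox{and}\quad\limsup\norm{x_n}\le\norm{u}+a+b.
\end{equation}
Only the lower estimate of $\sigma(x_n)$ needs an argument. Given $N\in\en$, take the function in $B_{L_\infty}$ which equals $\operatorname{sign}d_n$ on the support of $d_n$ for each $n\ge N$, and $\operatorname{sign}u$ elsewhere. Apply it to $x_n$, let $n\to\infty$ and then $N\to\infty$.

The next lemma is essentially known. The connection between compactness in measure and the strong Schur property goes back to \cite{BR}, see also \cite{GKL}.

\begin{lemma}\label{L:measure}
A subspace $X$ of $L_1$ has the $1$-Schur property if and only if each bounded sequence in $X$ has a subsequence converging in measure.
\end{lemma}

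\begin{proof}
We show that each of the two conditions holds if and only if $a=0$ for all split sequences in $X$. If $a=0$, then $x_n\to u$ in measure and $\limsup\norm{x_n}\le\sigma(x_n)$ by \eqref{eq:sigma}. This gives both `if' parts.

Now let $(x_n)$ be a split sequence in $X$ with $a>0$. If a subsequence converged in measure, the corresponding subsequence of $(v_n)$ would converge in measure, hence in the norm by uniform integrability. Its limit would be $0$, which is impossible. Further, $\liminf_m\norm{v_n-v_m}\ge\norm{v_n}$, so after passing to a subsequence we have $\norm{v_{2n}-v_{2n+1}}\to a'>0$. The sequence $y_n=x_{2n}-x_{2n+1}$ is split with parameters $(0,a',2b)$. By \eqref{eq:orth} and \eqref{eq:sigma} we get $\lim\norm{y_n}=a'+2b>\sigma(y_n)$. So $X$ fails the $1$-Schur property.
\end{proof}

Our embeddings use the decomposition of a function into horizontal layers. Let $\tau_k(t)=\max\{-k,\min\{k,t\}\}$ and set
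$$s_k(x)=\tau_k\circ x-\tau_{k-1}\circ x,\quad x\in L_1,\ k\in\en.$$
The functions $\tau_k-\tau_{k-1}$ are non-decreasing and their sum is the identity. Therefore
\begin{equation}\label{eq:layers}
\abs{s_k(x)}\le1,\qquad \sum_k s_k(x)=x,\qquad \sum_k\norm{s_k(x)-s_k(y)}=\norm{x-y}.
\end{equation}
We denote by $E_n$ the conditional expectation with respect to the dyadic intervals of length $2^{-n}$. Its range $F_n$ is isometric to $\ell_1^{2^n}$, and $E_n\to I$ uniformly on norm-compact subsets of $L_1$.

To pass from balls to the whole space we use a form of the usual barycentric gluing (cf.\ \cite{BaLa}).

\begin{lemma}\label{L:glue}
Let $X$ be a Banach space and $\eta>0$. There are numbers $R_i>0$ and functions $\alpha_i:X\to[0,1]$, $i\ge0$, such that $\sum_i\alpha_i=1$, $\alpha_i$ vanishes outside $R_iB_X$, and the following holds.

Let $Z_i$ be Banach spaces and let $f_i:X\to Z_i$ satisfy $\norm{f_i(y)}\le C(1+\norm{y})$ for all $i$ and $y$. Define $f(x)=(\alpha_i(x)f_i(x))_i\in(\bigoplus Z_i)_{\ell_1}$. Then, whenever $\norm{y}\le\norm{x}$,
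$$\Big|\norm{f(x)-f(y)}-\sum_i\alpha_i(x)\norm{f_i(x)-f_i(y)}\Big|\le2C\eta\norm{x-y}.$$
\end{lemma}

Note that only indices $i$ with $x,y\in R_iB_X$ contribute to the last sum.

\begin{proof}
Set $h(x)=\eta\log(1+\norm{x})$, $\alpha_i(x)=\max\{0,1-\abs{h(x)-i}\}$ and $R_i=e^{(i+1)/\eta}$. If $\norm{y}\le\norm{x}$, then
$$\sum_i\abs{\alpha_i(x)-\alpha_i(y)}\le2\abs{h(x)-h(y)}\le\frac{2\eta\norm{x-y}}{1+\norm{y}}.$$
It remains to write the $i$-th coordinate of $f(x)-f(y)$ as
$\alpha_i(x)(f_i(x)-f_i(y))+(\alpha_i(x)-\alpha_i(y))f_i(y)$.
\end{proof}

\section{A necessary condition}\label{sec:nec}

The argument in this section iterates Enflo's midpoint method, an idea due to Kalton \cite{K13}. We give the details because we need a constant which tends to $1$ together with the distortion.

\begin{prop}\label{P:nec}
Let $X$ be a subspace of $L_1$ which coarse Lipschitz embeds into $\ell_1$ with distortion $D$. Then $X$ has the $(2D-1)$-Schur property.
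\end{prop}

\begin{proof}
Let $f:X\to\ell_1$ satisfy \eqref{eq:CL} and let $(x_n)$ be a split sequence in $X$ with parameters $(u,a,b)$. By \eqref{eq:sigma} it is enough to show that $a+2b\le2Db$. All limits in $n,m,n_1,n_2,\dots$ below are taken along a fixed free ultrafilter. Set $\kappa=\lim_n\lim_m\norm{x_n-x_m}$. By \eqref{eq:orth} and the weak lower semicontinuity of the norm,
$$\kappa=\lim_n\lim_m\norm{x_n-u-v_m}+b\ge\lim_n\norm{x_n-u}+b=a+2b.$$
So we will prove that $\kappa\le2Db$.

Let $(w_n)$ be a bounded sequence in $\ell_1$ and let $w$ be its coordinatewise limit. Then $\lim_n\norm{w_n-p}=\norm{w-p}+\lim_n\norm{w_n-w}$ for each $p\in\ell_1$. Hence
\begin{equation}\label{eq:mid}
\lim_n(\norm{w_n-p}+\norm{w_n-q})\ge\norm{p-q}+\lim_n\lim_m\norm{w_n-w_m},\quad p,q\in\ell_1.
\end{equation}
For $h\in X$ set $N(h)=\sup_{z\in X}\norm{f(z+h)-f(z)}$. Given $t>0$, apply \eqref{eq:mid} to $w_n=f(z+tx_n)$, $p=f(z-h)$, $q=f(z+h)$ and take the supremum over $z$. We obtain
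\begin{equation}\label{eq:N}
\lim_n\big(N(h+tx_n)+N(h-tx_n)\big)\ge N(2h)+t\kappa-\theta.
\end{equation}
Let $\ep_1,\ep_2,\dots$ be independent symmetric signs. Set $\Phi_0=0$ and
$$\Phi_k(t)=\frac1t\lim_{n_1}\dots\lim_{n_k}\E\,N\Big(t\sum_{i=1}^k\ep_ix_{n_i}\Big).$$
By \eqref{eq:N} we have $\Phi_{k+1}(t)\ge\Phi_k(2t)+\frac\kappa2-\frac\theta{2t}$. Thus $\Phi_k(1)\ge\frac{k\kappa}2-\theta$.

On the other hand, fix $\eta>0$. By uniform integrability there is $C$ such that each $u+v_n$ is within distance $\eta$ of a function bounded by $C$. Estimating the bounded parts in $L_2$, we get
$$\Phi_k(1)\le D(C\sqrt k+k\eta+kb)+\theta.$$
We divide by $k$, let $k\to\infty$ and then $\eta\to0$. This gives $\kappa\le2Db$.
\end{proof}

\begin{cor}\label{cor:nec}
A Banach space which coarse Lipschitz embeds into $\ell_1$ is isomorphic to a subspace of $L_1$ and has the quantitative Schur property.
\end{cor}

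\begin{proof}
By \eqref{eq:CL}, each $(\theta+1)$-separated subset of the space is countable, so the space is separable. By Ribe's theorem \cite{Ribe} (see also \cite[Section 3.1]{GLZ}) its finite-dimensional subspaces embed linearly into $\ell_1$ with a uniform constant. Hence it is isomorphic to a subspace of $L_1$ by \cite{LP}, and Proposition~\ref{P:nec} applies.
\end{proof}

\section{The $1$-Schur property and almost isometric embeddings}\label{sec:main}

We fix a quotient map $Q:\ell_1\to L_1$, i.e., a linear operator mapping the open unit ball onto the open unit ball. The embeddings will be right inverses of $Q$.

\begin{prop}\label{P:section}
Let $X$ be a subspace of $L_1$ with the $1$-Schur property and let $\ep>0$. Then there is a uniformly continuous mapping $\varphi:X\to\ell_1$ such that
$$Q\varphi(x)=x\quad\mbox{and}\quad\norm{\varphi(x)-\varphi(y)}\le(1+\ep)\norm{x-y}+\ep\quad\mbox{for }x,y\in X.$$
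\end{prop}

\begin{proof}
Fix $\eta\in(0,1)$ and set $\omega(t)=\sum_{j=1}^\infty\min\{2t,\eta2^{-j}\}$. Then $\omega\le\eta$ and $\omega(t)\to0$ as $t\to0$.

\smallskip

\noindent{\tt Step 1:} A mapping on a ball.

\smallskip

Let $R>0$. If $x_n\to x$ in measure, then $s_k(x_n)\to s_k(x)$ in the norm by the dominated convergence theorem. So Lemma~\ref{L:measure} shows that each of the sets $s_k(RB_X)$ is relatively norm-compact. Hence we may choose integers $n(k,0)\le n(k,1)\le\dots$ such that
$$\norm{s_k(x)-E_{n(k,j)}s_k(x)}\le\eta2^{-k-j-3},\quad x\in RB_X,\ k\ge1,\ j\ge0.$$
Let $Z_R$ be the $\ell_1$-sum of the spaces $F_{n(k,j)}$, $k\ge1$, $j\ge0$. For $x\in RB_X$ set
$$\psi_R(x)_{k,0}=E_{n(k,0)}s_k(x),\qquad \psi_R(x)_{k,j}=(E_{n(k,j)}-E_{n(k,j-1)})s_k(x)\quad(j\ge1).$$
By \eqref{eq:layers}, the part of $\psi_R$ with $j=0$ is $1$-Lipschitz. The part with a fixed $j\ge1$ is $2$-Lipschitz and its values have norm at most $\eta2^{-j-1}$. Thus $\psi_R$ maps $RB_X$ into $Z_R$, $\psi_R(0)=0$, and
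$$\norm{\psi_R(x)-\psi_R(y)}\le\norm{x-y}+\omega(\norm{x-y}),\quad x,y\in RB_X.$$
Moreover, $\sum_{k,j}\psi_R(x)_{k,j}=\sum_ks_k(x)=x$. We set $\psi_R=0$ outside $RB_X$, so that $\norm{\psi_R(y)}\le1+\norm{y}$ on $X$.

\smallskip

\noindent{\tt Step 2:} Gluing and lifting.

\smallskip

Apply Lemma~\ref{L:glue} to the mappings $\psi_{R_i}$. We get a mapping $\psi$ from $X$ to $Z=(\bigoplus Z_{R_i})_{\ell_1}$ with
$$\norm{\psi(x)-\psi(y)}\le(1+2\eta)\norm{x-y}+\omega(\norm{x-y}),\quad x,y\in X.$$
Let $S:Z\to L_1$ be the operator which adds up all the coordinates. Then $\norm{S}\le1$ and $S\psi(x)=\sum_i\alpha_i(x)x=x$. Since $Z$ is isometric to $\ell_1$, there is an operator $U:Z\to\ell_1$ with $QU=S$ and $\norm{U}\le1+\eta$. If $\eta$ is small enough, $\varphi=U\circ\psi$ has the required properties.
\end{proof}

We can now prove the characterization.

\begin{thm}\label{T:main}
For a Banach space $X$ the following assertions are equivalent.
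\begin{enumerate}[$(i)$]
\item $X$ is linearly isometric to a subspace of $L_1$ and has the $1$-Schur property.
\item For each $\ep>0$ there is a uniformly continuous $\varphi:X\to\ell_1$ such that
$$\norm{x-y}\le\norm{\varphi(x)-\varphi(y)}\le(1+\ep)\norm{x-y}+\ep,\quad x,y\in X.$$
\item For each $D>1$, every uniformly separated subset of $X$ admits a bi-Lipschitz embedding into $\ell_1$ with distortion at most $D$.
\item For each $D>1$, $X$ coarse Lipschitz embeds into $\ell_1$ with distortion $D$.
\end{enumerate}
If they hold, then $X\oplus\ker Q$ is uniformly homeomorphic to a subspace of $\ell_1$.
\end{thm}

\begin{proof}
$(i)\implies(ii)$: Take $\varphi$ from Proposition~\ref{P:section}. The lower estimate holds because $x-y=Q(\varphi(x)-\varphi(y))$.

$(ii)\implies(iii)$: On a $\delta$-separated set the distortion of $\varphi$ is at most $1+\ep+\ep/\delta$.

$(iii)\implies(iv)$: Take a maximal $1$-separated set $A\subset X$. Compose a suitably scaled embedding of $A$ with a mapping $X\to A$ which moves each point by less than $1$.

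$(iv)\implies(i)$: The space $X$ is separable by Corollary~\ref{cor:nec}. Let $x_1,\dots,x_n\in X$ and let $c_1,\dots,c_n$ be real numbers with sum $0$. The metric of $\ell_1$ is of negative type, so
$$\sum_{i,j}c_ic_j\,\frac{\norm{f(tx_i)-f(tx_j)}}t\le0$$
for any $f:X\to\ell_1$ and $t>0$. Take $f$ satisfying \eqref{eq:CL}, let $t\to\infty$ and then $D\to1$. We obtain $\sum_{i,j}c_ic_j\norm{x_i-x_j}\le0$. By the theorem of Bretagnolle, Dacunha-Castelle and Krivine \cite{BDK} (see also \cite[Chapter 8]{BL}), a separable space whose norm satisfies all these inequalities is linearly isometric to a subspace of $L_1$. Proposition~\ref{P:nec} now gives the $c$-Schur property for each $c>1$, hence also for $c=1$.

Finally, let $X\subset L_1$ have the $1$-Schur property and set $Y=Q^{-1}(X)\subset\ell_1$. With $\varphi$ from Proposition~\ref{P:section}, the mapping $(x,z)\mapsto\varphi(x)+z$ is a uniformly continuous bijection of $X\oplus\ker Q$ onto $Y$. Its inverse $y\mapsto(Qy,y-\varphi(Qy))$ is uniformly continuous as well.
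\end{proof}

The last step is the device of Aharoni and Lindenstrauss \cite{AL}, which was used for uniformly continuous right inverses by Kalton \cite{K04}.

\begin{cor}\label{cor:BR}
There is a Banach space $X$ with the following properties.
\begin{enumerate}[$(a)$]
\item $X$ has the Daugavet property and fails the Radon--Nikod\'ym property. In particular, it is not isomorphic to a subspace of $\ell_1$, or of any separable dual space.
\item $X$ coarse Lipschitz embeds into $\ell_1$ with each distortion $D>1$.
\item $X$ is a complemented subspace of a Banach space which is uniformly homeomorphic to a subspace of $\ell_1$.
\end{enumerate}
Hence linear embeddability into $\ell_1$ is not preserved by uniform homeomorphisms.
\end{cor}

\begin{proof}
Bourgain and Rosenthal \cite{BR} constructed a subspace of $L_1$ without the Radon--Nikod\'ym property whose unit ball is relatively compact for convergence in measure. Kadets and Werner \cite[Section 2]{KW} showed that such a space may have the Daugavet property. By Lemma~\ref{L:measure} it has the $1$-Schur property, so Theorem~\ref{T:main} applies.
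\end{proof}

\begin{remarks}
(1) For locally finite subsets, bi-Lipschitz embeddability into $\ell_1$ does not require any Schur property. By Ostrovskii's theorem \cite{Ost}, it holds for all locally finite subsets of $L_1$. The content of assertion $(iii)$ lies in infinite bounded sets.

(2) The Kadets--Werner space is asymptotically midpoint uniformly convex but has no equivalent asymptotically uniformly convex norm, see \cite{Bau}. So Corollary~\ref{cor:BR} shows that \cite[Problem 3]{GLZ} has a negative answer already for the target space $\ell_1$.

(3) Proposition~\ref{P:nec} uses more about $\ell_1$ than its quantitative Schur property. Indeed, the Lipschitz-free space over a net in any Banach space has the $3$-Schur property by \cite{CK}. So every Banach space coarse Lipschitz embeds into a space with this property.
\end{remarks}

\section{A sufficient condition in terms of equivalent norms}\label{sec:renorm}

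In Theorem~\ref{T:main} a single norm has both the $1$-Schur property and an isometric embedding into $L_1$. We now separate these two requirements and weaken the first one.

\begin{thm}\label{T:renorm}
Let $X$ be isomorphic to a subspace of $L_1$. Assume that there is $D\ge1$ such that for each $c>1$ there is a norm $\abs{\cdot}$ on $X$ which has the $c$-Schur property and satisfies $\norm{\cdot}\le\abs{\cdot}\le D\norm{\cdot}$. Then $X$ coarse Lipschitz embeds into $\ell_1$.

In particular, this is true for any subspace of $L_1$ which has an equivalent norm with the $1$-Schur property.
\end{thm}

The sets $s_k(B_X)$ need no longer be relatively compact, so conditional expectations lose a part of each layer. The first lemma says that a bounded number of such losses is harmless. For $l,n\in\en$ consider the convex set
$$W(l,n)=\{u\in L_1\setsep \norm{u}_\infty\le4l,\ E_nu=0\}.$$
It contains $0$ and decreases as $n$ increases.

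\begin{lemma}\label{L:losses}
Let $X\subset L_1$ and let $\abs{\cdot}$ be a norm on $X$ with the $c$-Schur property, $c\ge1$, such that $\norm{\cdot}\le\abs{\cdot}\le D\norm{\cdot}$. Let $R>0$, $\ep>0$ and let $p\ge0$ be an integer. Then there is $\nu:\en\to\en$ such that
\begin{equation}\label{eq:losses}
\abs{h}\le c^pD\norm{h-u}+\ep
\end{equation}
whenever $h\in X$, $\norm{h}\le R$, $l_1,\dots,l_p\in\en$ and $u\in\sum_{i=1}^pW(l_i,\nu(l_i))$.
\end{lemma}

\begin{proof}
We use induction on $p$, the case $p=0$ being trivial. Let $\nu'$ work for $p-1$ and $\frac\ep{2c}$. Fix $l\in\en$ and one of the finitely many sets
$$C=\sum_{i=1}^{p-1}W(l_i,\nu'(l_i)),\quad l_1,\dots,l_{p-1}\le l.$$
We claim that, for $n$ large enough, \eqref{eq:losses} holds for all $u\in C+W(l,n)$ and all $h\in X$ with $\norm{h}\le R$. Granted this, choose $\nu(l)\ge\nu'(l)$ which works for all these sets $C$. Then $\nu$ is as required, since we may assume that $l_p$ is the largest of $l_1,\dots,l_p$.

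If the claim fails, there are $h_n\in X$ with $\norm{h_n}\le R$, $w_n\in C$ and $u_n\in W(l,n)$ such that
$$\abs{h_n}>c^pD\norm{h_n-w_n-u_n}+\ep.$$
The sequence $(u_n)$ is weakly null, as it is uniformly bounded and $E_nu_n=0$. Passing to a subsequence, we have $\abs{h_n}\to\alpha$ and $\norm{h_n-w_n-u_n}\to\beta$, where $\alpha\ge c^pD\beta+\ep$.

Let $\delta>0$. By \eqref{eq:schur} there is a functional $x^*$, of norm at most one with respect to $\abs{\cdot}$, such that
$$x^*(h_n)>\tfrac\alpha c-\delta\quad\mbox{and}\quad\norm{h_n-w_n-u_n}<\beta+\delta$$
for infinitely many $n$. By Mazur's theorem, some convex combination $(h,w,u)$ of these triples $(h_n,w_n,u_n)$ satisfies $\norm{u}<\delta$. Since $w\in C$, the choice of $\nu'$ yields
$$\tfrac\alpha c-\delta<\abs{h}\le c^{p-1}D(\beta+2\delta)+\tfrac\ep{2c}.$$
Letting $\delta\to0$ we get $\alpha\le c^pD\beta+\frac\ep2$, a contradiction.
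\end{proof}

To use this lemma we need to collect the layers of $x$ into a bounded number of groups, in a way which depends on $x$ in a Lipschitz manner. We do so at random. Let $\xi_1,\xi_2,\dots$ be independent random variables with $\PP(\xi_l\ge t)=e^{-t}$ for $t\ge0$. For $x\in L_1$ and $j\le l$ in $\en$ set
$$\begin{aligned}
m_j(x)&=\norm{s_j(x)}, & \Lambda(x)&=\{i\in\en\setsep\xi_i<m_i(x)\},\\
l_j(x)&=\min\{i\in\Lambda(x)\setsep i\ge j\},\quad & w_{j,l}(x)&=\PP(l_j(x)=l),
\end{aligned}$$
where $\min\emptyset=\infty$.

\begin{lemma}\label{L:random}
Let $x,y\in L_1$ and $\Delta=\sum_j\abs{m_j(x)-m_j(y)}$. Then:
\begin{enumerate}[$(a)$]
\item the expected cardinality of $\Lambda(x)$ is at most $\norm{x}$;
\item $\sum_jm_j(x)\PP(l_j(x)=\infty)\le1$;
\item $\sum_jm_j(y)\sum_{l\ge j}\abs{w_{j,l}(x)-w_{j,l}(y)}\le4\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion $(a)$ follows from $\PP(i\in\Lambda(x))\le m_i(x)$ and \eqref{eq:layers}. If $(a_j)$ is a summable sequence of non-negative numbers, then
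\begin{equation}\label{eq:riemann}
\sum_ja_j\exp\Big(-\sum_{n\ge j}a_n\Big)\le1,
\end{equation}
as the left-hand side is a lower Riemann sum of the function $e^{-t}$ on a subinterval of $[0,\infty)$. The choice $a_j=m_j(x)$ gives $(b)$.

To prove $(c)$, set $a_j=\min\{m_j(x),m_j(y)\}$ and $\pi_j=\PP(l_j(x)\ne l_j(y))$. Suppose that $l_j(x)\ne l_j(y)$ and that $i$ is the smaller of the two. Then $\xi_n\ge a_n$ for $j\le n<i$, and $\xi_i$ lies between $m_i(x)$ and $m_i(y)$. Hence
$$\pi_j\le\sum_{i\ge j}\abs{m_i(x)-m_i(y)}\exp\Big(-\sum_{n=j}^ia_n\Big).$$
We multiply by $a_j$, sum over $j$ and apply \eqref{eq:riemann} to each of the finite sequences $a_1,\dots,a_i$. This gives $\sum_ja_j\pi_j\le\Delta$, and so $\sum_jm_j(y)\pi_j\le2\Delta$. Finally, $\sum_l\abs{w_{j,l}(x)-w_{j,l}(y)}\le2\pi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:renorm}]
Changing $D$, we may assume that $X\subset L_1$. Fix $R>0$ and an integer $p\ge2R$. Lemma~\ref{L:losses} with $c=2^{1/p}$ provides $\nu$ such that
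\begin{equation}\label{eq:2D}
\norm{h}\le2D\norm{h-u}+1
\end{equation}
whenever $h\in2RB_X$ and $u$ is a sum of at most $p$ elements of $\bigcup_lW(l,\nu(l))$. For $x\in X$ define
$$f_R(x)=\Big(\big(w_{j,l}(x)E_{\nu(l)}s_j(x)\big)_{j\le l},\ \big(5m_j(x)\big)_j\Big).$$
It takes values in $(\bigoplus_{j\le l}F_{\nu(l)})_{\ell_1}\oplus_1\ell_1$, which is isometric to $\ell_1$, and $f_R(0)=0$.

Let $x,y\in X$, $h=x-y$ and $h_j=s_j(x)-s_j(y)$. Let $\Delta$ be as in Lemma~\ref{L:random} and set
$$S=\sum_{j\le l}w_{j,l}(x)\norm{E_{\nu(l)}h_j}.$$
Both $S$ and $\Delta$ are at most $\norm{h}$ by \eqref{eq:layers}. By Lemma~\ref{L:random}$(c)$, the norm of the first component of $f_R(x)-f_R(y)$ differs from $S$ by at most $4\Delta$. Therefore
\begin{equation}\label{eq:fR}
S+\Delta\le\norm{f_R(x)-f_R(y)}\le10\norm{x-y}.
\end{equation}

Assume now that $x,y\in RB_X$. The set $\Lambda(x)$ is almost surely finite, so we may consider the random function
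$$u=\sum_{l\in\Lambda(x)}(I-E_{\nu(l)})\sum_{j:\,l_j(x)=l}h_j.$$
Its $l$-th summand belongs to $W(l,\nu(l))$, because the inner sum has at most $l$ terms, each bounded by $2$. By Lemma~\ref{L:random}$(a)$, with probability at least $\frac12$ the set $\Lambda(x)$ has at most $p$ elements. Hence \eqref{eq:2D} implies $\norm{h}-1\le4D\,\E\norm{h-u}$. On the other hand,
$$h-u=\sum_{j:\,l_j(x)<\infty}E_{\nu(l_j(x))}h_j+\sum_{j:\,l_j(x)=\infty}h_j$$
and $\norm{h_j}\le2m_j(x)+\abs{m_j(x)-m_j(y)}$. So $\E\norm{h-u}\le S+2+\Delta$ by Lemma~\ref{L:random}$(b)$. Together with \eqref{eq:fR} this gives
$$\norm{f_R(x)-f_R(y)}\ge\frac{\norm{x-y}}{4D}-3,\quad x,y\in RB_X.$$

Finally, apply Lemma~\ref{L:glue} to the mappings $f_{R_i}$, with $C=10$ and $\eta=\frac1{160D}$. The resulting $f:X\to\ell_1$ satisfies
$$\frac{\norm{x-y}}{8D}-3\le\norm{f(x)-f(y)}\le11\norm{x-y},\quad x,y\in X,$$
so $8Df$ is a coarse Lipschitz embedding.
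\end{proof}

\section{Schur constants greater than one}\label{sec:example}

Let $H=\ell_1(\ell_2)$ be the space of matrices $(a_{n,i})_{n,i\in\en}$ with finite norm $\sum_n(\sum_ia_{n,i}^2)^{1/2}$. Its unit vectors are denoted by $e_{n,i}$, where $n$ is the row and $i$ the column. Let $\Pi$ be the set of all nonempty strictly increasing sequences in $\en$ of finite even length. Define a linear mapping $T:c_{00}(\Pi)\to H$ by
$$Te_\beta=e_{n_1,i_1}+\dots+e_{n_m,i_m}\quad\mbox{for }\beta=(n_1,i_1,\dots,n_m,i_m)\in\Pi.$$
For $\lambda>0$ let $X_\lambda$ be the completion of $c_{00}(\Pi)$ in the norm $\lambda\norm{\mu}_1+\norm{T\mu}$, where $\norm{\cdot}_1$ is the $\ell_1$-norm. All these norms are equivalent. The space $X_\lambda$ is isometric to a subspace of $\ell_1\oplus_1H$, and hence of $L_1$, since $\ell_2$ embeds isometrically into $L_1$.

\begin{thm}\label{T:example}
For each $\lambda>0$ the following assertions hold.
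\begin{enumerate}[$(a)$]
\item $X_\lambda$ has the $(1+\frac1\lambda)$-Schur property.
\item $X_\lambda$ does not coarse Lipschitz embed into $\ell_1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:example}$(a)$]
Given $N\in\en$, each $\beta\in\Pi$ has at most one pair with $n_j\le N<i_j$. Hence
\begin{equation}\label{eq:corner}
\norm{(T\mu)|_{[1,N]\times(N,\infty)}}\le\norm{\mu}_1,\quad\mu\in c_{00}(\Pi).
\end{equation}
It is enough to check \eqref{eq:schur} for a bounded sequence $(\mu_m)$ in $c_{00}(\Pi)$. Put $\sigma=\sigma(\mu_m)$, $\rho=\limsup\norm{\mu_m}$ and $h_m=T\mu_m$. Passing to a subsequence, we may assume that $\norm{\mu_m}\to\rho$, $\norm{\mu_m}_1\to\alpha$ and $h_m\to h\in H$ coordinatewise.

Fix $\ep>0$ and choose $N_0$ such that the part of $h$ outside $[1,N_0]^2$ has norm less than $\ep$. Passing to a further subsequence, we find $N_0<N_1<\dots$ such that $h_m$ is supported by $[1,N_m]^2$ and $\norm{(h_m-h)|_{[1,N_{m-1}]^2}}<\ep$. Let $r(n)=\min\{N_m\setsep N_m\ge n\}$ and let $J$ be the projection of $H$ onto the coordinates $(n,i)$ with $i\le r(n)$. The operator $\mu\mapsto(\lambda\mu,JT\mu)$ has norm at most one and takes values in an $\ell_1$-sum of finite-dimensional spaces. Thus
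$$\lambda\alpha+\limsup\norm{Jh_m}\le\sigma.$$

If $h_m-Jh_m$ is nonzero at $(n,i)$, then $r(n)<i\le N_m$, so $n\le N_{m-1}$ and $i>N_0$. The entries with $i\le N_{m-1}$ contribute at most $2\ep$ to its norm. The remaining ones contribute at most $\norm{\mu_m}_1$ by \eqref{eq:corner}. Therefore $\rho\le\sigma+\alpha+2\ep\le(1+\frac1\lambda)\sigma+2\ep$.
\end{proof}

For assertion $(b)$ we may take $\lambda=1$. Let $G$ be the additive group of integer-valued elements of $c_{00}(\Pi)$, with the norm of $X_1$. It is $1$-separated. Suppose that $F:X_1\to\ell_1$ is a coarse Lipschitz embedding. Then $x\mapsto F(tx)$ is bi-Lipschitz on $G$ for large $t$. So there are $D\ge1$, a countable set $\Gamma$ and $f:G\to\ell_1(\Gamma)$ with
\begin{equation}\label{eq:adm}
\norm{x-y}\le\norm{f(x)-f(y)}\le D\norm{x-y},\quad x,y\in G.
\end{equation}
We fix this $D$ and an integer $k\ge32D^2$. Any mapping satisfying \eqref{eq:adm}, for some countable $\Gamma$, will be called \emph{admissible}. For $w\in\ell_1(\Gamma)$ and $P\subset\Gamma$ we write $\norm{w}_P=\sum_{\gamma\in P}\abs{w(\gamma)}$.

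We are going to add up vectors whose images under $T$ are orthogonal in each row, while the corresponding increments of $f$ are large on disjoint sets of coordinates. The first lemma produces one such vector. For sets of integers, $S<I$ means $\max S<\min I$.

\begin{lemma}\label{L:new}
Let $q,M\in\en$ satisfy $M-k+1\ge2Dk^2q$. Let $g:G\to\ell_1(\Gamma)$ be admissible and let $P_0,\dots,P_M\subset\Gamma$ be pairwise disjoint finite sets. Let $S_1<I_1<\dots<S_M<I_M$ be finite subsets of $\en$ such that $\abs{S_j}=q$ and
\begin{equation}\label{eq:size}
\abs{I_j}>(1+2Dkq(M+1))^{d_j},\quad\mbox{where }d_j=2^M(\abs{P_0}+\abs{P_j})\prod_{l<j}\abs{I_l}.
\end{equation}
Then there are $z,u\in G$, a set $A\subset\{1,\dots,M\}$ with $\abs{A}=k$, and distinct $i_j^0,i_j^1\in I_j$ such that
\begin{enumerate}[$(a)$]
\item $\norm{z}+\norm{u}\le3q(M+1)$ and $\norm{u}_1=2q$;
\item $Tu=\sum_{j\in A}\sum_{n\in S_j}(e_{n,i_j^1}-e_{n,i_j^0})$;
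\item $\norm{g(z+u)-g(z)}_{P_*}\ge\sqrt2\,kq-1$, where $P_*=\Gamma\setminus(P_0\cup\bigcup_{j\in A}P_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S_j=\{n_{j,1},\dots,n_{j,q}\}$. For $i=(i_1,\dots,i_M)\in\prod_jI_j$ set
$$y(i)=\sum_{m=1}^qe_{(n_{1,m},\,i_1,\,\dots,\,n_{M,m},\,i_M)}\in G.$$
Then $\norm{y(i)}=q(M+1)$. If $i$ and $i'$ differ at exactly $p\ge1$ places, then $\norm{y(i)-y(i')}_1=2q$ and
\begin{equation}\label{eq:hamming}
\norm{y(i)-y(i')}=2q+\sqrt2\,pq.
\end{equation}

We choose distinct $i_j^0,i_j^1\in I_j$ successively for $j=M,M-1,\dots,1$ in such a way that
\begin{equation}\label{eq:blind}
\norm{g(y(i))-g(y(i'))}_{P_0\cup P_j}\le\tfrac1k
\end{equation}
whenever $i_j=i_j^0$, $i'_j=i_j^1$, $i_l=i'_l\in I_l$ for $l<j$, and $i_l=i'_l\in\{i_l^0,i_l^1\}$ for $l>j$. To see that this is possible, assign to each $i_j\in I_j$ the family of restrictions of $g(y(i))-g(0)$ to $P_0\cup P_j$, indexed by the permitted values of the other entries of $i$. With the maximum norm, these families lie in a ball of radius $Dq(M+1)$ in a space of dimension at most $d_j$. By \eqref{eq:size} and the usual volume estimate, two of them are at distance at most $\frac1k$.

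For $B\subset\{1,\dots,M\}$ let $y_B=y(i)$, where $i_j=i_j^1$ for $j\in B$ and $i_j=i_j^0$ otherwise. Set $V(B)=g(y_B)-g(y_\emptyset)$. If $\abs{B}=k-1$, then $\norm{V(B)}\le2Dkq$ by \eqref{eq:hamming}. Since the sets $P_j$ are disjoint,
$$\sum_{\abs{A}=k}\sum_{j\in A}\norm{V(A\setminus\{j\})}_{P_j}=\sum_{\abs{B}=k-1}\sum_{j\notin B}\norm{V(B)}_{P_j}\le\binom M{k-1}2Dkq\le\binom Mk.$$
So there is $A$ with $\abs{A}=k$ and $\sum_{j\in A}\norm{V(A\setminus\{j\})}_{P_j}\le1$. By \eqref{eq:blind} we get $\sum_{j\in A}\norm{V(A)}_{P_j}\le2$. Adding the elements of $A$ one at a time, we also get $\norm{V(A)}_{P_0}\le1$.

Set $z=y_\emptyset$ and $u=y_A-y_\emptyset$. Then $(a)$ and $(b)$ are clear. Moreover, \eqref{eq:adm} and \eqref{eq:hamming} give $\norm{V(A)}_{P_*}\ge2q+\sqrt2\,kq-3$, which implies $(c)$.
\end{proof}

Let $r\ge0$ be an integer. We call a pair $(u,S)$ an \emph{$r$-block} if
\begin{itemize}
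\item $u\in G$ and $\norm{u}_1\le2rk^{r-1}$;
\item $S\subset\en$, $\abs{S}=k^r$, and the rows of $Tu$ outside $S$ vanish;
\item each row of $Tu$ has Euclidean norm at most $\sqrt{2r}$.
\end{itemize}
Then $\norm{u}\le\rho_r$, where $\rho_r=2rk^{r-1}+\sqrt{2r}\,k^r$.

\begin{lemma}\label{L:blocks}
For each $r\ge0$ there is $C_r<\infty$ with the following property. For each admissible $f:G\to\ell_1(\Gamma)$, each finite $P\subset\Gamma$ and each $N\in\en$ there are an $r$-block $(u,S)$ with $\min S>N$ and $z\in G$ with $\norm{z}\le C_r$ such that
$$\norm{f(z+u)-f(z)}_{\Gamma\setminus P}\ge rk^r.$$
\end{lemma}

\begin{proof}
For $r=0$ take $u=z=0$ and $S=\{N+1\}$. We assume the statement for $r$ and prove it for $r+1$.

\smallskip

\noindent{\tt Step 1:} Choice of constants.

\smallskip

Let $q=k^r$, fix $M$ with $M-k+1\ge2Dk^2q$, and let $K=C_r+\rho_r+3q(M+1)$. Put $R_{M+1}=kK$ and, for $j=M+1,M,\dots,1$,
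$$t_j=\lceil10DR_j\rceil,\qquad R_{j-1}=R_j+2t_jK.$$
We will show that $C_{r+1}=R_0$ works. None of these numbers depends on $f$, $P$ or $N$.

\smallskip

\noindent{\tt Step 2:} Successive averaging.

\smallskip

Let $f,P,N$ be given. Set $f_0=f$, $\Gamma_0=\Gamma$ and $P_0=P$. For $1\le j\le M+1$ let $\Gamma_j=\Gamma_{j-1}\times\{0,\dots,t_j-1\}$. We identify a subset of $\Gamma_j$ with its preimage in each later $\Gamma_l$. This preserves finiteness and disjointness.

Suppose that an admissible $f_{j-1}:G\to\ell_1(\Gamma_{j-1})$ has been defined. Then $g_j(x)=f_{j-1}(2t_jx)/(2t_j)$ is admissible. Below we choose $z_j,u_j\in G$, $P_j\subset\Gamma_{j-1}$ and a number $a_j$ such that
\begin{equation}\label{eq:aj}
\norm{z_j}+\norm{u_j}\le K,\qquad\norm{g_j(z_j+u_j)-g_j(z_j)}_{P_j}\ge a_j.
\end{equation}
We then define $f_j:G\to\ell_1(\Gamma_j)$ by
\begin{equation}\label{eq:average}
f_j(x)(\gamma,m)=\frac1{t_j}f_{j-1}\big(x+2t_jz_j+(2m+1)u_j\big)(\gamma).
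\end{equation}
This mapping is admissible again, and the translations in \eqref{eq:average} have norm at most $2t_jK=R_{j-1}-R_j$.

Let first $j\le M$. We apply the induction hypothesis to $g_j$, to the finite set $P_0\cup\dots\cup P_{j-1}$, and to $N$ if $j=1$ or to $\max I_{j-1}$ if $j>1$. This provides $z_j$, an $r$-block $(u_j,S_j)$ and a finite set $P_j$, disjoint from $P_0,\dots,P_{j-1}$, such that \eqref{eq:aj} holds with $a_j=rq-\frac1{10}$. Next we choose a finite set $I_j>S_j$ which avoids the nonzero columns of $Tu_j$ and satisfies \eqref{eq:size}, where $P_0$ and $P_j$ are counted as subsets of $\Gamma_M$. These cardinalities are already known, since $t_1,\dots,t_M$ were fixed in Step 1.

For $j=M+1$ we apply Lemma~\ref{L:new} to $g_{M+1}$ and to the sets just constructed. It provides $z_{M+1}$, $u_{M+1}$ and $A$. Then \eqref{eq:aj} holds with $P_{M+1}=P_*$ and $a_{M+1}=\sqrt2\,kq-1$.

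\smallskip

\noindent{\tt Step 3:} If $1\le j\le M+1$, $x\in G$ and $\norm{x}\le kK$, then
\begin{equation}\label{eq:detect}
\norm{f_{M+1}(x+u_j)-f_{M+1}(x-u_j)}_{P_j}\ge2a_j-\tfrac15.
\end{equation}

\smallskip

Indeed, let $y\in G$ and $\norm{y}\le R_j$. The increments of $f_{j-1}$ which form $f_j(y+u_j)-f_j(y-u_j)$ telescope. So the triangle inequality, \eqref{eq:adm} and \eqref{eq:aj} give
$$\begin{aligned}
\norm{f_j(y+u_j)-f_j(y-u_j)}_{P_j}&\ge\frac1{t_j}\norm{f_{j-1}(y+2t_j(z_j+u_j))-f_{j-1}(y+2t_jz_j)}_{P_j}\\
&\ge2a_j-\frac{2D\norm{y}}{t_j}\ge2a_j-\frac15.
\end{aligned}$$
By \eqref{eq:average}, the left-hand side of \eqref{eq:detect} is an average of such quantities over points $y$ with $\norm{y-x}\le R_j-R_{M+1}$. These points satisfy $\norm{y}\le R_j$, so \eqref{eq:detect} follows.

\smallskip

\noindent{\tt Step 4:} The new block.

\smallskip

Let $A'=A\cup\{M+1\}$ and $S=\bigcup_{j\in A}S_j$. For $\ep\in\{-1,1\}^{A'}$ set $u_\ep=\sum_{j\in A'}\ep_ju_j$. Then $\abs{S}=k^{r+1}$, $\min S>N$ and
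$$\norm{u_\ep}_1\le k\cdot2rk^{r-1}+2q=2(r+1)k^r.$$
The rows of $Tu_\ep$ outside $S$ vanish. If $n\in S_j$ with $j\in A$, then only $Tu_j$ and $Tu_{M+1}$ contribute to the $n$-th row, and they use different columns. So this row has norm at most $\sqrt{2r+2}$. Thus $(u_\ep,S)$ is an $(r+1)$-block.

Fix $j\in A'$ and all the signs except $\ep_j$. The two corresponding vectors $u_\ep$ are $x\pm u_j$, where $\norm{x}\le kK$. By \eqref{eq:detect} and the triangle inequality, the mean of $\norm{f_{M+1}(u_\ep)-f_{M+1}(0)}_{P_j}$ over all $\ep$ is therefore at least $a_j-\frac1{10}$. The sets $P_j$, $j\in A'$, are pairwise disjoint and do not meet $P_0$. Hence for some $\ep$ we have
$$\norm{f_{M+1}(u_\ep)-f_{M+1}(0)}_{\Gamma_{M+1}\setminus P_0}\ge k\big(rq-\tfrac15\big)+\sqrt2\,kq-\tfrac{11}{10}\ge(r+1)kq,$$
where we used $q\ge1$ and $k\ge32$. By \eqref{eq:average}, the left-hand side is an average of numbers $\norm{f(z+u_\ep)-f(z)}_{\Gamma\setminus P}$ with $z\in G$ and $\norm{z}\le R_0$. One of them is at least $(r+1)k^{r+1}$.
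\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:example}$(b)$]
If an embedding exists, there is an admissible mapping. Apply Lemma~\ref{L:blocks} to it with $r=k$. By \eqref{eq:adm} we get $k^{k+1}\le D\rho_k$, that is, $k\le D(2+\sqrt{2k})$. This is false, as $k\ge32D^2$.
\end{proof}

So the condition in Corollary~\ref{cor:nec} is not sufficient, and the constant $D$ in Theorem~\ref{T:renorm} cannot be allowed to depend on $c$. We also get a purely linear consequence. It may be compared with \cite{NPS}, where all finite values of the Schur constant are realized by equivalent norms on $\ell_1$.

\begin{cor}
For each $c>1$ there is a subspace of $L_1$ with the $c$-Schur property which has no equivalent norm with the $1$-Schur property. It is not isomorphic to any subspace of $L_1$ whose unit ball is relatively compact for convergence in measure.
\end{cor}

\begin{proof}
Take $X_\lambda$ with $\lambda=\frac1{c-1}$ and combine Theorem~\ref{T:example}, Theorem~\ref{T:renorm} and Lemma~\ref{L:measure}.
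\end{proof}

\section{Final remarks and open problems}

Theorem~\ref{T:main} describes all spaces which embed with distortion arbitrarily close to $1$. For arbitrary distortion we do not have a characterization. We have the sufficient condition of Theorem~\ref{T:renorm} and the necessary condition of Corollary~\ref{cor:nec}, and the latter is not sufficient.

\begin{ques}
Does every Banach space which coarse Lipschitz embeds into $\ell_1$ satisfy the assumption of Theorem~\ref{T:renorm}? If not, is there another linear description of these spaces?
\end{ques}

The necessary condition might become sufficient under an assumption on the local structure.

\begin{ques}
Does every separable $\mathcal L_1$-space with the quantitative Schur property coarse Lipschitz embed into $\ell_1$?
\end{ques}

Finally, we do not know whether the subspace of $\ell_1$ in Corollary~\ref{cor:BR}$(c)$ may be replaced by the whole space, even if complementation is not required.

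\begin{ques}
Is every subspace of $L_1$ with the $1$-Schur property isomorphic to a subspace of a Banach space uniformly homeomorphic to $\ell_1$?
\end{ques}

\end{document}
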